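\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Q}{\mathsf Q}
\newcommand{\T}{\mathsf T}
\newcommand{\PP}{\mathsf P}
\newcommand{\D}{\mathsf D}
\newcommand{\dd}{\mathsf d}
\newcommand{\bM}{\mathbf M}
\newcommand{\bW}{\mathbf W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}

\begin{document}

\title[Traveling Maxwellians for all inverse power laws]{Global stability and scattering of traveling Maxwellians for the non-cutoff Boltzmann equation: the strong collision regime and all inverse power laws}
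\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every traveling Maxwellian on $\R^3_x$ is nonlinearly stable for the non-cutoff Boltzmann equation when $\gamma>-3$ and $\gamma+2s<1$. This range contains every inverse power law. The perturbations have finitely many derivatives and are small relative to the Maxwellian. He and Li treated $-2<\gamma<0$. The main new case is the strong collision regime $\gamma\le-2$, where the collision frequency is not integrable in time. There the solution scatters in $L^1_{x,v}$ to a free wave that is Gaussian in $x$ for each velocity, and we find the sharp rate. In the whole range, an open dense set of perturbations stays at a positive distance from the Maxwellian.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Boltzmann equation
\begin{equation}\label{BE}
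\partial_tF+v\cdot\nabla_xF=\Q(F,F),\qquad t\ge0,\quad x,v\in\R^3,
\end{equation}
near its Maxwellian solutions of finite mass.

\subsection{Assumptions on the collision operator}
We use the standard notation
\[
\Q(f,g)=\int_{\R^3\times\mathbb S^2}B\,(f'_*g'-f_*g)\,d\sigma dv_*,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,
\]
where $B=|v-v_*|^\gamma b(\cos\theta)$ and $\theta$ is the angle between $v-v_*$ and $\sigma$. We assume:
\begin{itemize}
\item[(A1)] $b=0$ for $\theta>\pi/2$, and $\sin\theta\,b(\cos\theta)\sim\theta^{-1-2s}$ on $(0,\pi/2]$, with $0<s<1$;
\item[(A2)] $\gamma>-3$ and $\nu:=\gamma+2s<1$.
\end{itemize}
The potential $r^{-1/s}$ has $\gamma=1-4s$ and $\nu=1-2s$, so it is admissible for every $s\in(0,1)$.

\subsection{Traveling Maxwellians and the scaled equation}
A \emph{traveling Maxwellian} is a positive function $\cM$ of finite mass for which both sides of \eqref{BE} vanish. By Levermore's classification (see \cite{BGGL,HL}), after a translation and a Galilean boost,
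\[
\cM=m\exp\Big\{-\tfrac12\big[\mathsf a|v|^2+2\mathsf b\,v\cdot(x-tv)+\mathsf c|x-tv|^2+2v\cdot\mathsf Ax\big]\Big\}.
\]
Here $m,\mathsf a,\mathsf c>0$, the matrix $\mathsf A$ is skew, and $(\mathsf{ac}-\mathsf b^2)I+\mathsf A^2=\mathsf B^2$ with $\mathsf B$ positive definite.

We use the scaling of He and Li \cite{HL} and also compactify time. Put $\lambda=(\mathsf a-2\mathsf bt+\mathsf ct^2)^{1/2}$, $\tau=\int_0^t\lambda^{-2}$, and
\begin{equation}\label{scaling}
F(t,x,v)=mG(\tau,\Xi_t(x,v)),\qquad
\Xi_t(x,v)=\Big(\frac{\mathsf Bx}\lambda,\ \lambda v+\frac{(\mathsf b-\mathsf ct+\mathsf A)x}\lambda\Big).
\end{equation}
Then $\tau$ ranges over a bounded interval $[0,\tau_\infty)$, and $\delta:=\tau_\infty-\tau\sim\lr t^{-1}$. With $z=(x,v)$, equation \eqref{BE} becomes
\begin{equation}\label{SE}
\PP G:=(\partial_\tau+\T)G=a(\tau)\Q(G,G),\qquad
\T=\Omega z\cdot\nabla_z,\quad
\Omega=\begin{pmatrix}-\mathsf A&\mathsf B\\-\mathsf B&\mathsf A\end{pmatrix},
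\end{equation}
where $a=m\lambda^{-1-\gamma}\sim\delta^{1+\gamma}$. Free transport becomes the rotation $U_\tau=e^{\tau\Omega}$, and $\cM$ becomes
\[
\bM=\rho\mu,\qquad \rho=e^{-|x|^2/2},\quad \mu=e^{-|v|^2/2}.
\]
Following \cite{HL}, we speak of the \emph{weak collision regime} if $\int a<\infty$, that is, $\gamma>-2$. Otherwise we speak of the \emph{strong collision regime}.

\subsection{Problem, difficulty and strategy}

\subsubsection{Main problems and short review}
He and Li \cite{HL} consider two questions. Is $\cM$ stable, and do nearby solutions scatter? Does a nearby solution with the same conserved quantities converge to $\cM$?

\noindent$\bullet$ For cutoff kernels in the weak regime, see Toscani \cite{To}, Alonso and Gamba \cite{AG}, and the scattering theory of Bardos, Gamba, Golse and Levermore \cite{BGGL}. For long-range interactions near vacuum, see Luk \cite{Luk} and Chaturvedi \cite{Ch}.

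\noindent$\bullet$ Without cutoff, \cite{HL} proves stability in polynomially weighted Sobolev spaces, and scattering in $L^1$, for $-2<\gamma<0$. It also shows that nonzero small perturbations in a Gevrey-type class do not converge to $\cM$ when $s<1/3$ and $-2<\gamma\le-2s$.

\noindent$\bullet$ The results we know in the strong regime concern the Landau equation. Chaturvedi and Luk \cite{CL} prove \emph{linear} stability of traveling Maxwellians for the Coulomb potential. They show that the microscopic part decays while the macroscopic part in general does not, and they leave nonlinear stability open. X.~Li \cite{Li} constructs nonlinear solutions near vacuum for a class of data that are \emph{analytic} in $v$ and decay polynomially in $v$. These scatter to a thermalized profile. Finite regularity is left open there.

We know of no earlier nonlinear stability theorem for traveling Maxwellians when $\gamma\le-2$, nor for the non-cutoff equation when $\gamma\ge0$.

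\subsubsection{Difficulties and strategies}
Let $\gamma\le-2$. At fixed $x$, \eqref{SE} is the homogeneous equation run for the long time $\rho(x)\int a$, perturbed by a transport that acts for the short time $\delta$. This picture also underlies \cite{Li}. There are three difficulties.

\underline{(1).} Every point eventually thermalizes, however small $\rho(x)$ is. So the perturbation must be small compared with $\rho(x)$, with no loss in the Gaussian exponent. On bounded intervals of $t$ we obtain this from a maximum principle for the derivatives of $G/\bM$. The same argument settles the weak regime.

\underline{(2).} The macroscopic part does not decay, so we linearize around the local Maxwellian $M$ of $G$, as in \cite{LYY}. An estimate at fixed $x$ then loses a derivative through $\T$, while an energy with weight $1/M$ loses a factor $|v|^3$. Both obstructions are pointed out in \cite{Li}. We use the weight
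\[
\frac1{M+\omega\mu^\beta},\qquad \omega\sim\min\{\rho,\delta^{-2-\gamma}\},\quad\beta<1 .
\]
It may be viewed as a variational form of Caflisch's splitting \cite{Ca}, and it has neither loss.

\underline{(3).} The resulting energy grows, and each further derivative costs a factor $\delta^{2+\gamma}$. The estimate at fixed $x$ loses one derivative but gains a factor $\delta$. Since $\gamma>-3$, the two estimates close together. A hierarchy of bounded and growing norms is also used in the linear analysis of \cite{CL}.

Other borrowed ideas are Gaussian barriers \cite{GPV}, the treatment of $\Q$ as an integro-differential operator \cite{Si}, Bernstein's technique for such operators \cite{CDV}, and Oleinik's use of $|\nabla k|^2\ls k$ for degenerate diffusions.

\subsection{Notations and main results}

\subsubsection{Notations}
\noindent$\bullet$ $\lr z=(1+|z|^2)^{1/2}$, and $\lr{\cdot,\cdot}$ is the inner product of $L^2_v$. All $C^j$ norms are supremum norms. Collision integrals are principal values at $\theta=0$, and we omit $d\sigma dv_*$.

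\noindent$\bullet$ The fields $\D_i=(U_\tau e_i)\cdot\nabla_z$, $1\le i\le6$, form an orthonormal frame and commute with $\PP$. By translation invariance, $\Q$ obeys the Leibniz rule for them.

\noindent$\bullet$ We put $\cL_fg=\Q(f,g)+\Q(g,f)$ and
\[
\cJ^V_k\ell=\int BV_*k'_*(\ell'-\ell),\qquad \cS^Vk=\int BV_*(k'_*-k_*).
\]
If $W$ is a Maxwellian in $v$, then $\Q(Wk,W\ell)=W(\cJ^W_k\ell+\ell\,\cS^Wk)$. We drop the superscript when it is clear.

\noindent$\bullet$ \emph{Interpolation} means the Gagliardo--Nirenberg--Sobolev inequalities on balls of radius $\lr z^{-1}$, or on boxes with sides $\lr x^{-1}$ and $\lr v^{-1}$. On these sets Gaussian weights vary by bounded factors. The resulting polynomial factors are absorbed by lowering a Gaussian exponent.

\subsubsection{Main results}
Put $\mathfrak n(t)=e+\int_0^t\lr{t'}^{-3-\gamma}dt'$ and
\[
\mathsf r(t)=\lr t^{-2-\gamma}\quad(\gamma>-2),\qquad
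\mathsf r(t)=\frac{\sqrt{\log\mathfrak n(t)}}{\mathfrak n(t)}\quad(\gamma\le-2).
\]
For large $t$, $\mathsf r\sim t^{2+\gamma}\sqrt{\log t}$ if $\gamma<-2$, and $\mathsf r\sim\sqrt{\log\log t}/\log t$ if $\gamma=-2$.

\begin{theorem}[Scaled equation]\label{thm1}
Assume {\rm(A1)--(A2)}. Fix $\cM$, an integer $n\ge3$ and $\beta_0\in[\frac12,1)$. There are $N\in\mathbb N$ and $\eps_0,c,C>0$ such that the following holds whenever $G(0)=\bM(1+h_0)$ and $\eps:=\|h_0\|_{W^{N,\infty}}\le\eps_0$.

\underline{(i) (Stability)} Equation \eqref{SE} has a solution $G\ge0$ on $[0,\tau_\infty)$ with
\[
\sup_\tau\|\bM^{-\beta_0}(G(\tau)-\bM)\|_{W^{n,\infty}}\le C\eps .
\]
It is unique among nonnegative solutions with $\bM^{-1/2}G\in L^\infty_{\rm loc}([0,\tau_\infty);W^{3,\infty})$. If $\gamma>-2$, one may take $N=n$ and $\beta_0=1$.

\underline{(ii) (Scattering)} There is $G_\infty$ with $\|G(\tau)\circ U_{-\delta}-G_\infty\|_{L^1}\le C\eps\,\mathsf r(t)$. If $\gamma\le-2$, then $G_\infty$ is a local Maxwellian, and there are arbitrarily small data for which the left side is at least $c\eps\,\mathsf r(t)$ for all large $t$.

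\underline{(iii) (Far field)} For almost every $x$,
\[
\Big|\int\big(G_\infty-G(0)\circ U_{-\tau_\infty}\big)\,dv\Big|\le C\eps\lr x^{-c}\rho(x).
\]
\end{theorem}

For the original equation, write $F^\sharp(t,x,v)=F(t,x+tv,v)$ and $\cM_0=\cM(0)$.

\begin{theorem}[Boltzmann equation]\label{thm2}
Assume {\rm(A1)--(A2)}. Let $\cM$ be any traveling Maxwellian, $n\ge3$ and $\beta_0\in[\frac12,1)$. There are $N,\eps_0,C$ such that the following holds for $F(0)=\cM_0(1+h_0)$ with $\eps:=\|h_0\|_{W^{N,\infty}}<\eps_0$.

\underline{(i) (Stability and scattering)} Equation \eqref{BE} has a global solution $F\ge0$, unique in the class corresponding to Theorem \ref{thm1}. There is $F_\infty$ such that for all $t\ge0$,
\[
\|\cM_0^{-\beta_0}(F^\sharp(t)-\cM_0)\|_{W^{n,\infty}}\le C\eps,\qquad
\|F^\sharp(t)-F_\infty\|_{L^1}\le C\eps\,\mathsf r(t).
\]
If $\gamma\le-2$, then $F_\infty(\cdot,v)$ is an isotropic Gaussian in $x$ for each $v$, and the rate $\mathsf r$ is optimal.

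\underline{(ii) ($\cM$ is not asymptotically stable)} For $h_0$ in an open dense subset $\mathcal U$ of the ball $\{\eps<\eps_0\}$,
\[
\inf_{t\ge0}\|F(t)-\cM(t)\|_{L^1}>0 .
\]
The set $\mathcal U$ is also dense among the data that have the same conserved quantities as $\cM$, and it contains arbitrarily small $h_0\in C_c^\infty$ of that kind.
\end{theorem}

The conserved quantities are the integrals of $F$ against $1$, $v$, $x-tv$, $|v|^2$, $v\cdot(x-tv)$, $|x-tv|^2$ and $v\wedge x$.

\subsubsection{Comments on the theorems}
\underline{(1).} The range $-2<\gamma<0$ of \cite{HL} is extended on both sides. For inverse power laws, the new cases are $s\le\frac14$ and $s\ge\frac34$. The mass of $\cM$ need not be small.

\underline{(2).} Our perturbations are bounded by a small multiple of $\cM_0$, whereas \cite{HL} allows polynomial tails. So for $-2<\gamma<0$ our stability statement does not contain theirs. In the strong regime, a perturbation with polynomial tails dominates $\cM$ far out. That leads to the problem near vacuum, which we do not treat.

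\underline{(3).} By the Csisz\'ar--Kullback inequality, Theorem \ref{thm2}(ii) shows that the relative entropy does not tend to zero. This needs neither Gevrey regularity nor any further restriction on $(\gamma,s)$. We do not decide whether some exceptional $h_0\ne0$ outside $\mathcal U$ gives a solution converging to $\cM$.

\section{Proof of Theorem \ref{thm1}: local theory and the weak collision regime}

Until the end of Section \ref{sec3} we assume $h_0\in C_b^\infty$. Put
\[
\Upsilon=\lr z^\nu e^{-|x|^2/10},\qquad q=\frac1{1-\max\{\nu,0\}}.
\]
We also use the integrable kernels $B^\iota=\min\{|v-v_*|^\gamma,\iota\}\min\{b,\iota/\theta\}$, $\iota\ge1$. If $|\nabla_v^jV|\ls\bM^{1/3}$ for $j\le2$, Lemma \ref{point} gives, for $B$ and uniformly for all $B^\iota$,
\begin{equation}\label{JS}
|\cS^Vk|\ls\Upsilon\|k\|_\infty,\qquad|\cJ^V_k\ell|\ls\Upsilon\|k\|_\infty\|\ell\|_{C^2}.
\end{equation}

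\subsection{A maximum principle}

\begin{lemma}\label{mor}
There is a bounded function $\psi$, with $\nabla_v\psi$ and $\nabla_v^2\psi$ bounded, such that $\T\psi\ge c\lr ze^{-|x|^2/10}-C$.
\end{lemma}

\begin{proof}
Take $\psi=\chi(x/\lr z)\arctan(x\cdot v/\lr z)$, where $0\le\chi\le1$ is smooth, equals $1$ near $0$, and has small support. We have $\T\lr z=0$ and $\T(x\cdot v)\ge c|v|^2-C|x|^2$. On the support of $\chi(x/\lr z)$, the latter is at least $c\lr z^2-C$. Also $\T[\chi(x/\lr z)]$ is bounded. Hence $\T\psi\ge c\chi\lr z\lr x^{-2}-C$. Where $\chi\ne1$, the function $\lr ze^{-|x|^2/10}$ is bounded.
\end{proof}

\begin{lemma}\label{max}
Let $V\ge0$ be as in \eqref{JS}, and let $0\le k\le\mathfrak b$. Let $Z\ge0$ be bounded and continuous on $[\tau_1,\tau_2]\times\R^6$, $C^1$ along $\PP$ and $C^2$ in $v$. If
\[
\PP Z\le a\cJ^V_kZ+\mathfrak b\,a\Upsilon\sup_zZ(\tau),
\]
then $\sup Z(\tau_2)\le C\sup Z(\tau_1)\exp\big(C_{\mathfrak b}\int_{\tau_1}^{\tau_2}(1+a^q)\big)$, with $C$ independent of $\mathfrak b$.
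\end{lemma}

\begin{proof}
Let $\hat Z=Z\exp(-\psi-C_{\mathfrak b}\int_{\tau_1}^\tau(1+a^q))$, and suppose $S:=\sup\hat Z>\sup\hat Z(\tau_1)$. For small $\varsigma>0$, the function $\hat Z-\varsigma\log\lr z$ attains its maximum at a point $(\tau,z)$ with $\tau>\tau_1$ and $\hat Z\ge S/2$. There $\PP\hat Z\ge0$. As a function of $v'$, $e^\psi\hat Z$ is touched from above at $v$ by
\[
e^{\psi(x,v')}\big(\hat Z(\tau,z)+\varsigma\log\lr{(x,v')}-\varsigma\log\lr z\big).
\]
Since $\lr{(x,v')}\le\lr z\lr{v_*}$, the proof of Lemma \ref{point} gives $\cJ_k(e^\psi\hat Z)\le C\mathfrak b\Upsilon(S+\varsigma)$. For $\varsigma\le S$ we get
\[
0\le-\big(\T\psi+C_{\mathfrak b}(1+a^q)\big)\hat Z+C\mathfrak b\,a\Upsilon S .
\]
By Young's inequality, $C\mathfrak b\,a\lr z^\nu\le\frac c2\lr z+C'(\mathfrak ba)^q$. By Lemma \ref{mor}, the right side is therefore negative if $C_{\mathfrak b}$ is large. This is a contradiction.
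\end{proof}

\subsection{Local theory}

\begin{proposition}\label{loc}
Let $W=\bM^\beta$ with $\beta\in[\frac12,1]$, and let $G(\tau_1)=W(1+h_1)\ge0$ with $h_1\in C_b^\infty$. Let $\tau_1<\tau_2<\tau_\infty$ and $\mathcal I=\int_{\tau_1}^{\tau_2}(1+a^q)$. There are constants $C_j$ and $C_{j,\mathfrak b}$ with the following property. If $C_2\|h_1\|_{C^2}e^{C_{2,\mathfrak b}\mathcal I}<\mathfrak b$ for some $\mathfrak b\ge1$, then \eqref{SE} has a solution $G=W(1+h)\ge0$ on $[\tau_1,\tau_2]$, and
\begin{equation}\label{locest}
\|h(\tau)\|_{C^j}\le C_j\|h_1\|_{C^j}e^{C_{j,\mathfrak b}\mathcal I}\qquad(j\ge2).
\end{equation}
Nonnegative solutions with $\bM^{-1/2}G\in L^\infty([\tau_1,\tau_2];W^{3,\infty})$ are unique.
\end{proposition}

\begin{proof}
With $k=1+h$, the equation is $\PP h=a(\cJ_kh+k\,\cS h)$.

\underline{\it Step 1: Derivative estimate.} We work with $B^\iota$, and our constants do not depend on $\iota$. Let $Z=\sum_{|\alpha|\le j}|\D^\alpha h|^2$. Then
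\[
2\sum_{|\alpha|\le j}\D^\alpha h\,\cJ_k\D^\alpha h=\cJ_kZ-\Gamma,\qquad
\Gamma=\sum_{|\alpha|\le j}\int B^\iota W_*k'_*\big((\D^\alpha h)'-\D^\alpha h\big)^2 .
\]
Apply $\D^\alpha$ to the equation. Consider the terms coming from $k\cS h$, and those coming from $\cJ_kh$ in which at least two derivatives fall on $W_*k'_*$. By \eqref{JS}, each is bounded by $C\Upsilon\|k\|_{C^i}\|h\|_{C^{i'}}$ with $i,i'\le j$ and $i+i'\le j+2$. By log-convexity of the $C^i$ norms, this is at most $C\Upsilon(1+\|h\|_{C^2})\|h\|_{C^j}$.

Apart from $\cJ_k\D^\alpha h$, the remaining terms have the following form in the Carleman variables \eqref{carl}:
\[
I=\iint\mathsf K\;\D\big[W(x,u+\xi)k(x,u)\big]\,\big(\ell(v+\xi)-\ell(v)\big)\,d\xi du,\qquad \ell=\D^{\alpha'}h,\quad|\alpha'|<j .
\]
Since $\mathsf K$ is even in $\xi$, up to an error $O(\Upsilon\|k\|_{C^1}\|h\|_{C^j})$ we may restrict to $|\xi|\le1$ and replace $\ell(v+\xi)-\ell(v)$ by
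\[
\int_0^1\xi\cdot\big(\nabla_v\ell(v+\varsigma\xi)-\nabla_v\ell(v)\big)\,d\varsigma .
\]
Let $\underline W(u)=\inf_{|\xi|\le1}W(x,u+\xi)$. As $k\ge0$, we have $|\nabla k|^2\ls k\|k\|_{C^2}$. So for $|\xi|\le1$,
\[
\big|\D[W(x,u+\xi)k(x,u)]\big|^2\ls\|k\|_{C^2}\,k(x,u)\,\underline W(u)\,\bM(x,u)^{1/3}.
\]
Substitute $\xi\to\xi/\varsigma$ in the plane of integration and use \eqref{Kscale}. This gives
\[
\iint_{|\xi|\le1}\mathsf K\,k\,\underline W\,|\nabla_v\ell(v+\varsigma\xi)-\nabla_v\ell(v)|^2\,d\xi du\ls\varsigma^{-1}\Gamma .
\]
By the Cauchy--Schwarz inequality and \eqref{basic},
\[
|I|\ls(\Upsilon\|k\|_{C^2}\Gamma)^{1/2}\int_0^1\varsigma^{-1/2}d\varsigma+\Upsilon\|k\|_{C^1}\|h\|_{C^j}.
\]
Young's inequality now absorbs $\Gamma$, and we obtain
\[
\PP Z\le a\cJ_kZ+C_j\,a\Upsilon(1+\|h\|_{C^2})\sup Z .
\]
By Lemma \ref{max}, \eqref{locest} holds as long as $\|h\|_{C^2}\le\mathfrak b$. The case $j=2$ and the hypothesis show that this bound persists up to $\tau_2$.

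\underline{\it Step 2: Existence.} For the kernel $B^\iota$, the collision term is a bounded bilinear map on each $C_b^j$. Picard iteration along $U_\tau$ gives a smooth local solution. It is nonnegative by the usual splitting into gain and loss. By Step 1 it extends to $[\tau_1,\tau_2]$ with the bounds \eqref{locest}. A subsequence converges locally uniformly, with all $z$-derivatives, as $\iota\to\infty$. By dominated convergence in the symmetrized integrals of Lemma \ref{point}, the limit solves \eqref{SE}.

\underline{\it Step 3: Uniqueness.} Take $\beta=\frac12$. The difference $d=k^1-k^2$ of two solutions satisfies
\[
\PP d=a(\cJ_{k^1}d+d\,\cS k^1+\cJ_dk^2+k^2\cS d).
\]
By \eqref{JS}, Lemma \ref{max} applies to $Z=d^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1} for $\gamma>-2$}
We have $\int_0^{\tau_\infty}a^q<\infty$. Indeed, if $\nu>0$, the condition $(1+\gamma)q>-1$ is equivalent to $s<1$. Proposition \ref{loc} with $\beta=\mathfrak b=1$ gives (i). By \eqref{JS}, $h=G/\bM-1$ satisfies
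\begin{equation}\label{Ph}
|\PP h|\ls\eps\,a\Upsilon .
\end{equation}
Integrating along $U_\tau$ gives (ii), because $\int\bM\Upsilon\,dz<\infty$ and $\int_\tau^{\tau_\infty}a\ls\delta^{2+\gamma}$.

Along a trajectory $|z|$ is constant, and Lemma \ref{mor} gives
\begin{equation}\label{disp}
\int_0^{\tau_\infty}\Upsilon(U_\tau z)\,d\tau\ls\lr z^{\nu-1}.
\end{equation}
Splitting at $\delta=\lr z^{-1}$, we get $\int a\Upsilon(U_\tau z)\,d\tau\ls\lr z^{\nu-1}+\lr z^{2s-2}$. Together with \eqref{Ph}, this proves (iii). \qed

\section{Proof of Theorem \ref{thm1}: the strong collision regime}\label{sec3}

Now $\gamma\le-2$, so $-3<\nu<0$. Put
\[
\vartheta=-2-\gamma\in[0,1),\qquad\zeta=\delta^\vartheta,\qquad\text{so that}\quad a\sim(\zeta\delta)^{-1}.
\]
The norms $\|\cdot\|_\beta$ and $[\,\cdot\,]_\beta$ are defined in Subsection \ref{apx2}.

\subsection{The bootstrap}
We choose parameters in the following order.
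\begin{itemize}
\item A number $0<\eta\le\min\{1-\beta_0,(1-\vartheta)/100\}$, so small that $[\mu-\mu^\beta]_\beta\le c_0/2$ for $1-2\eta\le\beta\le1$. Here $c_0$ comes from Lemma \ref{tri}.
\item A large integer $L$. We set
\[
J=L+8,\qquad N=2L+8,\qquad p=p_0+\vartheta L,\qquad K=4p+4 .
\]
The number $p_0\ge2$ is fixed in Lemma \ref{top} and does not depend on $L$.
\item A time $\tau_0$ with $\delta_0=\tau_\infty-\tau_0$ small.
\end{itemize}
Until Subsection \ref{end}, implicit constants do not depend on $\tau_0$, and $\tau\ge\tau_0$.

For small $\eps$, Proposition \ref{loc} gives the solution on $[0,\tau_0]$, and
\[
\eps_1:=\|G(\tau_0)/\bM-1\|_{C^N}\le C(\tau_0)\eps .
\]

We need a Maxwellian barrier that keeps the factor $\rho$ at late times. Write $U_\delta=(U^{ij})$ in $3\times3$ blocks, and put
\[
y=v+(U^{22})^{-1}U^{21}x=v+O(\delta)x .
\]
Since $\PP(U_\delta z)=0$, we have $\PP(U^{22}y)=0$, and so $|\PP|y|^2|\le C_\Omega|y|^2$. Let
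\[
\bW=\bM e^{\kappa|y|^2/2},\qquad\kappa=\tfrac\eta{32}e^{C_\Omega(\tau-\tau_0)}\le\tfrac\eta{16}.
\]
Then $\bW$ is a Maxwellian in $v$, and
\begin{equation}\label{bar}
\PP\bW\ge0,\qquad\bM\le\bW\le\bM^{1-\eta/8},\qquad\bW\ls\rho\mu^{0.99}\ \text{ if }\delta|x|\le1 .
\end{equation}

Let $[\tau_0,\tau_{\max})$ be the largest interval on which the solution exists with $G/\bM^{1-\eta/4}$ locally bounded in $C_b^\infty$ and $G/\bW$ locally bounded in $L^\infty$.

\begin{lemma}\label{cont}
We have $\tau_{\max}>\tau_0$. If $\tau_{\max}<\tau_\infty$, then $\|G/\bM^{1-\eta/4}\|_{C^2}+\|G/\bW\|_\infty$ is unbounded on $[\tau_0,\tau_{\max})$.
\end{lemma}

\begin{proof}
The existence time in Proposition \ref{loc} depends only on the $C^2$ norm and on a bound for $a$. For the kernel $B^\iota$, Picard iteration also converges in the norm $\|G/\bW\|_\infty$, because $\PP\bW\ge0$ and $\bW'\bW'_*=\bW\bW_*$. The quotient $k=G/\bW$ satisfies $\PP k\le a\cJ_kk+Ca\Upsilon\|k\|_\infty^2$. By Lemma \ref{max}, it stays bounded for a time that depends only on its initial supremum and on $a$, uniformly in $\iota$.
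\end{proof}

Write $g=G-\bM$, $\tilde g=g/\rho$ and $\tilde G=G/\rho$. For $\alpha=(\alpha',\alpha'')$, and at fixed $(\tau,x)$, put
\[
\dd^\alpha=\lr x^{-|\alpha'|}\partial_x^{\alpha'}\partial_v^{\alpha''},\qquad
|f|_j^2=\sum_{|\alpha|\le j}\int|\dd^\alpha f|^2\mu^{-1}dv .
\]
The \emph{inner region} $\cO_\tau=\{x:\rho(x)\ge\delta^K\}$ increases with $\tau$. In it, $|x|^2\le2K\log(1/\delta)$. For $\tau_*<\tau_{\max}$ define
\begin{gather*}
\Lambda=\sup_z\frac{|g|}\bW,\qquad
\mathcal N=\sup_{x\in\cO_\tau}|\tilde g|_J,\qquad
\mathcal E^2=\int\frac{|\nabla^Ng|^2}{\rho^{2-2\eta}\mu^{1-2\eta}}\,dz,\\
X=\eps_1+\sup_{\tau_0\le\tau\le\tau_*}(\Lambda+\mathcal N+\delta^p\mathcal E),\qquad
Y=\eps_1+\delta_0^{(1-\vartheta)/4}X .
\end{gather*}

\begin{proposition}\label{boot}
There is $\eps_2=\eps_2(\delta_0)>0$ such that $X\le\eps_2$ implies $X\ls Y$.
\end{proposition}

The proposition follows from Lemmas \ref{low}, \ref{barrier} and \ref{top} below. In the next four subsections we assume $X\le\eps_2$ and $\tau\in[\tau_0,\tau_*]$.

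\subsection{The outer region and the transport term}

\begin{lemma}\label{outer}
We have
\begin{align}
|\nabla^jg|&\ls X\delta^{-p}\bM^{-2\eta}\rho\mu^{1/2}&&(j\le N-4),\label{p1}\\
|\nabla^jg|&\ls X\delta^{-p}\rho^{0.9}\mu^{0.62}&&(j\le J+2).\label{p2}
\end{align}
If $\rho(x)\le\delta^K$ and $j\le J$, then
\begin{equation}\label{p3}
\big|\nabla^j\big(g(\tau)-g(\tau_0)\circ U_{\tau_0-\tau}\big)\big|\ls X\delta\rho\mu^{0.55},\qquad|\tilde g|_J\ls Y .
\end{equation}
For all $x$,
\begin{equation}\label{p4}
|\tilde g|_J\ls X,\qquad|\dd^\alpha\tilde g|\ls X\mu^{0.54}\quad(|\alpha|\le J/2+2).
\end{equation}
\end{lemma}

\begin{proof}
Interpolating between $|g|\le X\bM^{1-\eta/8}$ and $\mathcal E\le X\delta^{-p}$ gives \eqref{p1}. Since $J+2\le\frac23(N-4)$, interpolating between the same bound for $g$ and \eqref{p1} gives \eqref{p2}.

We have $\Q(G,G)=\cL_\bM g+\Q(g,g)$. So \eqref{p2} and Lemma \ref{point} with $V=\mu^{0.6}$ give
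\[
|\nabla^j\Q(G,G)|\ls X\delta^{-2p}\rho^{1.8}\mu^{0.6}\qquad(j\le J).
\]
Integrate along $U_\tau$ from $\tau_0$. The rotation is $O(\delta_0)$-close to the identity, and $\int_{\tau_0}^\tau a\ls\delta^{-1}$. So the first quantity in \eqref{p3} is $O(X\delta^{-2p-1}\rho^{1.6}\mu^{0.55})$. When $\rho\le\delta^K$ we have $\rho^{0.6}\le\delta^{2p+2}$, which proves the first bound.

Next, $g(\tau_0)\circ U_{\tau_0-\tau}$ is $\bM$ times a function of $C^N$ norm $O(\eps_1)$. Hence $|\dd^\alpha\tilde g|\ls Y\mu^{0.54}$ for $|\alpha|\le J$ and $\rho\le\delta^K$. This proves the rest of \eqref{p3}, and \eqref{p4} for these $x$. With the bound on $\mathcal N$, we get $|\tilde g|_J\ls X$ everywhere.

Finally, near $\cO_\tau$ we have $|\tilde g|\ls X\mu^{0.99}$ by \eqref{bar}. By Sobolev's inequality in $v$, $|\dd^\alpha\tilde g|\ls X\mu^{0.49}$ for $|\alpha|\le J-2$. Since $J/2+2\le\frac23(J-2)$, interpolation on boxes completes \eqref{p4}.
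\end{proof}

\begin{lemma}\label{force}
For all $x$, $|\rho^{-1}\T g|_4\ls X\lr x^2$. For $x\in\cO_\tau$, $|\rho^{-1}\T g|_J\ls X\delta^{-1+(1-\vartheta)/4}$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{p4}. Let $x\in\cO_\tau$. Where $\mu(v)\le\delta^{4K}$, \eqref{p2} gives, for $j\le J+1$,
\[
\rho^{-1}\mu^{-1/2}|\nabla^jg|\ls X\delta^{-p-0.1K}\mu^{0.12}\le X\mu^{0.02}.
\]
This region therefore contributes $O(X\lr x)$.

Where $\mu(v)\ge\delta^{4K}$, we have $\bM\ge\delta^{5K}$ and $|z|^2\ls\log(1/\delta)$. Let $f=\partial^\alpha g$ with $|\alpha|\le J$, let $e$ be a unit vector of $\R^6$, and put $\mathsf h=\delta^{(1+\vartheta)/2}$. Taylor's formula gives constants $c_i$ with
\[
\partial_ef(z)=\mathsf h^{-1}\sum_{i=0}^{L-5}c_if(z+i\mathsf he)+O\Big(\mathsf h^{L-5}\sup_{B(z,L\mathsf h)}|\nabla^{L-4}f|\Big).
\]
The weights $\rho$ and $\mu$ vary by bounded factors on these balls. By \eqref{p4}, the sum has $L^2_v(\mu^{-1})$ norm $O(X\mathsf h^{-1}\lr x^J\rho)$ on this region. Since $J+L-4=N-4$, \eqref{p1} bounds the remainder by $CX\delta^\Theta\rho\mu^{1/2}$, where
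\[
\Theta=\tfrac{1+\vartheta}2(L-5)-p-10\eta K\ge\tfrac{1-\vartheta}{10}L-2p_0-6 .
\]
This is positive for large $L$. All other factors are powers of $\log(1/\delta)$. Since $\frac{1+\vartheta}2<1-\frac{1-\vartheta}4$, the lemma follows.
\end{proof}

\subsection{Estimates at fixed $x$}
Let $\Psi=(1,v,|v|^2)$. Write $\tilde G=\tilde M+r$, where $\tilde M$ is a Maxwellian and $\int r\Psi\,dv=0$. Put $M=\rho\tilde M$ and $R=\rho r$.

We have $\tilde M=\mu e^{\mathbf c\cdot\Psi}$, where $\mathbf c$ is a smooth function of $\int\tilde g\Psi\,dv$ that vanishes at $0$. The conservation laws give $\partial_\tau\int\tilde g\Psi\,dv=-\int\rho^{-1}\T g\,\Psi\,dv$. By \eqref{p4} and Lemma \ref{force}, for $|\alpha|\le J$ and $j\le J$,
\begin{equation}\label{mom}
|\dd^\alpha\mathbf c|\ls X,\qquad|\partial_\tau\mathbf c|\ls X\lr x^2,\qquad|\partial_\tau\tilde M|_j\ls|\rho^{-1}\T g|_j .
\end{equation}
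In particular, \eqref{p4} also holds for $r$. Put $\mathfrak m(\tau)=\int_{\tau_0}^\tau a$, and fix $\varpi\in(1,2]$ with $\varpi\vartheta<1$.

\begin{lemma}\label{low}
For all $x$, $|\tilde g|_J\ls Y$ and $|r|_4\ls X(1+\rho\mathfrak m)^{-\varpi}$.
\end{lemma}

\begin{proof}
\underline{\it Step 1: Energy inequality.} The equation for $r$ is
\[
\partial_\tau r=a\rho\big(\cL_\mu r+\cL_{\tilde M-\mu}r+\tfrac12\cL_rr\big)-\rho^{-1}\T g-\partial_\tau\tilde M .
\]
For $j\le J$ and a small constant $\hbar$, put
\[
e_j=\sum_{|\alpha|\le j}\hbar^{2|\alpha|}|\dd^\alpha r|_0^2,\qquad d_j=\sum_{|\alpha|\le j}\hbar^{2|\alpha|}\|\dd^\alpha r\|_1^2 .
\]
Apply $\dd^\alpha$, test with $\hbar^{2|\alpha|}\mu^{-1}\dd^\alpha r$, and sum.

The span of $\Psi$ is closed under differentiation, so $\int\dd^\alpha r\,\Psi\,dv=0$. By Lemma \ref{amuxy}(c), the terms $a\rho\cL_\mu\dd^\alpha r$ contribute at most $-ca\rho d_j$. By \eqref{trieq}, the terms with a derivative on $\rho\mu$ contribute at most $C\hbar a\rho d_j$. The other collision terms contribute at most $C_\hbar Xa\rho d_j$. Here we use $[\dd^\alpha(\tilde M-\mu)]_1\ls X$ for $|\alpha|\le J$. In the quadratic terms we use the symmetry of $\cL$ and the bound $[\dd^\alpha r]_1\ls X$ for $|\alpha|\le J/2$. Fixing $\hbar$, and then taking $X$ small, we get
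\begin{equation}\label{en}
\partial_\tau e_j+ca\rho\,d_j\le Ce_j^{1/2}|\rho^{-1}\T g|_j .
\end{equation}

\underline{\it Step 2: Boundedness.} Outside $\cO_\tau$, use \eqref{p3}. For $x\in\cO_\tau$, let $\tau_x\ge\tau_0$ be the first time at which $x$ is in the inner region. At that time $|\tilde g|_J\ls Y$, by \eqref{p3} or by the data at $\tau_0$. Lemma \ref{force} gives $\int_{\tau_x}^\tau|\rho^{-1}\T g|_J\ls Y$. Now \eqref{mom} and \eqref{en} give $|\tilde M-\mu|_J+|r|_J\ls Y$.

\underline{\it Step 3: Decay.} Put $\Sigma=1+\rho\mathfrak m$, so that $\partial_\tau\Sigma=a\rho$. Split at $\lr v=\Sigma^{1/6}$. Since $\nu>-3$, \eqref{p4} gives
\[
d_4\ge c\Sigma^{-1/2}(e_4-CX^2\Sigma^{-10}).
\]
We also have $e_4\ls X^2$, and $2\varpi\Sigma^{-1}\le c\Sigma^{-1/2}$ for large $\Sigma$. So \eqref{en} and Lemma \ref{force} give
\[
\partial_\tau(\Sigma^{2\varpi}e_4)\le CX^2\Sigma^{-2}\partial_\tau\Sigma+CX\lr x^2\Sigma^\varpi(\Sigma^{2\varpi}e_4)^{1/2}.
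\]
There is nothing to prove while $\Sigma\le2$. Afterwards $\Sigma\le2\rho\mathfrak m$. Since $\mathfrak m\ls\delta^{-\vartheta}\log(1/\delta)$ and $\varpi\vartheta<1$, we have $\int\lr x^2(\rho\mathfrak m)^\varpi d\tau\ls1$. Integration gives $\Sigma^{2\varpi}e_4\ls X^2$.
\end{proof}

\subsection{The Gaussian bound}

\begin{lemma}\label{barrier}
We have $\Lambda\ls Y$.
\end{lemma}

\begin{proof}
Put $\ell=g/\bW$, $k_0=\bM/\bW=e^{-\kappa|y|^2/2}$ and $k=k_0+\ell\ge0$. All operators carry the weight $\bW$. From $\PP g=a(\Q(G,g)+\Q(g,\bM))$ and $\PP\bW\ge0$, the function $Z=\ell^2$ satisfies
\begin{equation}\label{Z}
\PP Z\le a\cJ_kZ+2aH,\qquad H=Z\,\cS k_0+\ell\,(\ell\,\cS\ell+k_0\cS\ell+\cJ_\ell k_0).
\end{equation}
By Lemma \ref{point}, $|H|\ls\rho^{1/3}\lr v^\nu\Lambda^2$. In particular, $a|H|\ls\Lambda^2$ outside $\cO_\tau$.

Let $x\in\cO_\tau$, so that $\delta|x|$ is small. Completing the square gives
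\[
\bW=\rho_0\,\mu^{1-\kappa}(v-v_0),\qquad\rho_0\sim\rho,\quad|v_0|\ls\delta|x|,\quad\|k_0(\cdot+v_0)-\mu^\kappa\|_\infty\ls\delta|x| .
\]
By Lemmas \ref{point} and \ref{neg}, $\cS k_0\le-c\rho\lr v^\nu$ for large $|v|$. Next, $|v|\le2|v'|+|v_*|$, so $\mu_*^{1/6}k_0(v')\ls e^{-c|v|^2}$. The proof of Lemma \ref{point} then gives $|\cJ_\ell k_0|\ls\Lambda\rho\lr v^\nu e^{-c|v|^2}$. For large $|v|$ we conclude that
\[
H\le\rho\lr v^\nu\big(-cZ+C\Lambda^2(\Lambda+e^{-c|v|^2})\big).
\]
So there is $V_0$ such that $H\le0$ whenever $x\in\cO_\tau$, $|v|\ge V_0$ and $Z\ge\Lambda^2/2$. If $x\in\cO_\tau$ and $|v|\le V_0$, then $|\ell|\ls Y$ by Lemma \ref{low}. At $\tau_0$ we have $|\ell|\le\eps_1$.

Let $\hat Z=e^{-C'(\tau-\tau_0)}Z$ with $C'$ a large constant. Suppose that $S=\sup\hat Z$ exceeds a large multiple of $Y^2$. For small $\varsigma$, take a maximum point of $\hat Z-\varsigma\log\lr z$. There $\tau>\tau_0$, $\hat Z\ge S/2$ and $Z\ge\Lambda^2/2$, and the point is not in $\{x\in\cO_\tau,\ |v|\le V_0\}$. As in Lemma \ref{max}, $\cJ_k\hat Z\le C\varsigma$ there. Since $a$ is bounded on $[\tau_0,\tau_*]$, \eqref{Z} gives
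\[
0\le\PP\hat Z\le(C-C')\hat Z+o(1)\qquad(\varsigma\to0).
\]
This is a contradiction.
\end{proof}

\subsection{The top-order energy}

\begin{lemma}\label{top}
There is $p_0\ge2$, independent of $L$, for which $\delta^p\mathcal E\ls Y$.
\end{lemma}

\begin{proof}
For $J\le j\le N$ and a constant $C_\eta$ fixed in Step 1, put
\[
\beta_j=1-\eta-\frac{j\eta}{2N}-C_\eta(\tau-\tau_0),\qquad
\omega=\frac{\rho\zeta}{\rho+\zeta},\qquad H_j=M+\omega\mu^{\beta_j}.
\]
For small $\delta_0$, $\beta_j\in[1-2\eta,1-\eta]$. For small $X$, $\rho\mu^{3/2}\ls M\ls\rho\mu^{1-\eta/2}$. With $\phi_\alpha=\D^\alpha g/H_{|\alpha|}$, define
\[
E_j=\sum_{|\alpha|=j}\int\frac{|\D^\alpha g|^2}{\rho^{\beta_j}H_j}\,dz,\qquad
D_j=\sum_{|\alpha|=j}\int a\omega\rho^{1-\beta_j}\|\mu^{\beta_j}\phi_\alpha\|_{\beta_j}^2\,dx .
\]
On $[\tau_0,\tau_*]$, all $z$-derivatives of $g$ are $O(\bM^{1-\eta/3})$. So these integrals are finite and the computations below are justified.

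Fix $|\alpha|=j$ and drop the indices on $\beta$, $H$ and $\phi$. We have $\PP\D^\alpha g=a(\cL_G\D^\alpha g+S)$. Here $S$ is a sum of terms $\cL_f\D^{\alpha'}g$ with $|\alpha'|<j$, where $f$ is either a derivative of $\bM$ or a derivative of $g$ of order at most $N/2$. Then
\[
\frac d{d\tau}\int\frac{|\D^\alpha g|^2}{\rho^\beta H}\,dz
=2a\int\rho^{-\beta}\lr{\cL_G(H\phi)+S,\phi}\,dx-\int\frac{|\D^\alpha g|^2}{\rho^\beta H}\,\PP\log(\rho^\beta H)\,dz .
\]

\underline{\it Step 1: The weight.} We have $\rho^\beta H=\rho^\beta M+\omega\bM^\beta$. By \eqref{mom}, for small $X$,
\begin{align*}
\PP\log(\omega\bM^\beta)&\ge\tfrac12C_\eta|z|^2-C|z|^2-\delta^{-1},\\
\PP\log(\rho^\beta M)&\ge\tfrac12C_\eta|x|^2-C\lr x^2\lr v^3 .
\end{align*}
The second line enters with the factor $M/H\le\min\{1,C(1+\rho/\zeta)\mu^{\eta/2}\}$. Therefore
\[
\lr v^3M/H\le C\log^{3/2}(2+\rho/\zeta).
\]
If $\rho\le\zeta$, the bad term is at most $C\lr x^2$. A large $C_\eta$ absorbs it up to a constant. If $\rho>\zeta$, then $|x|^2\le2\log(1/\delta)$, and the bad term is at most $C\log^{5/2}(1/\delta)$. So for small $\delta_0$,
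\[
\PP\log(\rho^\beta H)\ge-2/\delta .
\]

\underline{\it Step 2: The linearized operator.} We split
\[
\lr{\cL_G(H\phi),\phi}=\lr{\cL_M(M\phi),\phi}+\omega\lr{\cL_G(\mu^\beta\phi),\phi}+\lr{\cL_R(M\phi),\phi}.
\]
The first term equals $-\frac14\int BMM_*(\phi'+\phi'_*-\phi-\phi_*)^2\,dv\le0$.

By Sobolev's inequality, $[f]_\beta\ls|f|_4$ for $\beta\le1-\eta$. So $[\tilde G-\mu^\beta]_\beta\le c_0$. By \eqref{coer}, the second term is at most
\[
-c\,\omega\rho\|\mu^\beta\phi\|_\beta^2+C\omega\int M\phi^2dv .
\]
Since $a\omega\le a\zeta\ls\delta^{-1}$, the last integral contributes at most $C\delta^{-1}E_j$, with $C$ independent of $L$.

For the third term, Lemma \ref{low} gives
\[
[R]_\beta\ls\frac{X\rho}{1+\rho\mathfrak m}\le X\min\Big\{\rho,\frac1{1+\mathfrak m}\Big\}\le C(\delta_0)X\omega .
\]
The functions $\tilde M\mu^{-\beta}$ form a bounded set of Schwartz functions. So Lemma \ref{amuxy}(a) gives $\|M\phi\|_\beta\ls\rho\|\mu^\beta\phi\|_\beta$. By \eqref{trieq}, the third term is at most $C(\delta_0)X\omega\rho\|\mu^\beta\phi\|_\beta^2$. It is absorbed if $\eps_2(\delta_0)$ is small.

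\underline{\it Step 3: The commutators.} Since $N/2+4=J$, \eqref{p4} gives $[f]_\beta\ls\lr x^N\rho$ for each $f$ occurring in $S$. By \eqref{trieq} and Young's inequality, $\cL_f\D^{\alpha'}g$ contributes a small multiple of $D_j$, plus
\begin{equation}\label{comm}
C\int a\lr x^{2N}\rho^{1-\beta_j}\omega^{-1}\|\D^{\alpha'}g\|_{\beta_j}^2\,dx .
\end{equation}
Let $i=|\alpha'|$, and note that $\rho/\omega\le2/\zeta$.

If $i<J$, then $\|\D^{\alpha'}g\|_{\beta_j}\ls Y\lr x^J\rho$ by Lemmas \ref{amuxy}(a) and \ref{low}. So \eqref{comm} is $O(a\zeta^{-1}Y^2)=O(\delta^{-3}Y^2)$.

If $J\le i<j$, then $\beta_i-\beta_j\ge\eta/(2N)$. So the functions $\rho^{-1}H_i\,\mu^{-(\beta_i+\beta_j)/2}$ form a bounded set of Schwartz functions of $v$. Hence
\[
\|\D^{\alpha'}g\|_{\beta_j}\ls\rho\|\mu^{\beta_i}\phi_{\alpha'}\|_{\beta_i}.
\]
Since $\lr x^{2N}\rho^{\beta_i-\beta_j}$ is bounded, \eqref{comm} is $O(\zeta^{-2}D_i)$.

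\underline{\it Step 4: Conclusion.} With $C_*$ independent of $L$, we have proved
\[
\frac{dE_j}{d\tau}+cD_j\le\frac{C_*}\delta E_j+C\zeta^{-2}\sum_{J\le i<j}D_i+C\delta^{-3}Y^2 .
\]
Put $m_j=C_*+4+2\vartheta(j-J)$. Then
\[
\frac d{d\tau}(\delta^{m_j}E_j)+c\,\delta^{m_j}D_j\le C\sum_{J\le i<j}\delta^{m_i}D_i+CY^2 .
\]
Since $\omega\ge\frac12\zeta\rho$, we have $\delta_0^{m_j}E_j(\tau_0)\ls\eps_1^2$. Induction on $j$ gives $\delta^{m_j}E_j+\int\delta^{m_j}D_j\,d\tau\ls Y^2$. Finally, $\rho^{\beta_N}H_N\ls\rho^{2-2\eta}\mu^{1-2\eta}$, so $\mathcal E^2\ls E_N$. The lemma follows with $p_0=C_*/2+2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1} for $\gamma\le-2$}\label{end}

\underline{\it Step 1: Global existence.} Fix $\delta_0$ so small that Proposition \ref{boot} reads as follows: $X\le\eps_2$ implies $X\le C\eps_1$. From now on, constants may depend on $\delta_0$.

For $\tau_*=\tau_0$ we have $X\ls\eps_1$. The functions $\mathcal N$ and $\mathcal E$ are continuous, and $\Lambda$ is lower semicontinuous. By \eqref{Z} and Lemma \ref{max}, $\Lambda$ grows at most by a fixed factor over short intervals. So for small $\eps$, a continuity argument gives $X\ls\eps$ for every $\tau_*<\tau_{\max}$.

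Thus $|g|\ls\eps\bM^{1-\eta/8}$. By \eqref{p4}, $|\nabla^jg|\ls\eps\bM^{0.49}$ for $j\le J-2$. If $L$ is large in terms of $n$ and $\eta$, interpolation gives
\[
\|g/\bM^{1-\eta/4}\|_{C^n}\ls\eps .
\]
Lemma \ref{cont} yields $\tau_{\max}=\tau_\infty$, and (i) follows.

\underline{\it Step 2: Scattering.} By \eqref{mom}, $M(\tau)$ converges to a local Maxwellian $G_\infty$, and $\|M-G_\infty\|_{L^1}\ls\eps\delta$. By (i) and $\bM\circ U_{-\delta}=\bM$, we have $\|G\circ U_{-\delta}-G\|_{L^1}\ls\eps\delta$. Since $\varpi>1$ and $e+\mathfrak m\sim\mathfrak n$, Lemma \ref{low} gives
\[
\|R\|_{L^1}\ls\eps\int\frac{\rho\,dx}{(1+\rho\mathfrak m)^\varpi}
=C\eps\int_0^1\frac{\sqrt{\log(1/\rho)}}{(1+\rho\mathfrak m)^\varpi}\,d\rho\ls\eps\,\mathsf r(t).
\]
Since $\delta=o(\mathsf r(t))$, the upper bound in (ii) follows.

\underline{\it Step 3: The far field.} For bounded $x$, (iii) follows from (i). Let $|x|$ be large, and put $\bar h=h_0\circ U_{-\tau_\infty}$. The point $x$ enters the inner region at the time $\tau_x$ at which $\delta=\rho^{1/K}$. Use \eqref{Ph} and \eqref{disp} on $[0,\tau_0]$, then \eqref{p3}, and then the Lipschitz bound on $h_0$. This gives
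\[
\|\tilde g(\tau_x,x)-\mu\bar h(x)\|_{L^1_v}\ls\eps\lr x^{-1}.
\]
In the equation $\partial_\tau\tilde g=-\rho^{-1}\T g+a\rho\,\Q(\tilde G,\tilde G)$, the two terms on the right have $L^1_v$ norms $O(\eps\lr x^2)$ and $O(\eps a\rho)$. This follows from Lemma \ref{force}, \eqref{p4} and Lemma \ref{point}. Hence
\begin{equation}\label{far}
\|\tilde g(\tau,x)-\mu\bar h(x)\|_{L^1_v}\ls\eps\big(\lr x^{-1}+\rho\,\mathfrak m(\tau)\big)\qquad(\tau\ge\tau_x).
\end{equation}
The collision term has zero integral in $v$. So for $\int(\tilde g-\mu\bar h)\,dv$ the term $\rho\mathfrak m$ is absent. Letting $\tau\to\tau_\infty$ proves (iii).

\underline{\it Step 4: Optimality.} Choose $h_0$ so that $\bar h=\eps'\cos v_1$. Then $\eps'\sim\eps$. Since $\cos v_1$ is not in the span of $\Psi$, the function $\mu(1+\bar h)$ has $L^1_v$ distance at least $c\eps$ from all Maxwellians when $\eps$ is small.

Consider the shell $c_1/2\le\rho\mathfrak m\le c_1$, with $c_1$ a small constant. For large $t$ it lies in $\cO_\tau$, and $|x|$ is large on it. By \eqref{far}, $\|G(\tau,x)-G_\infty(x)\|_{L^1_v}\ge\frac c2\eps\rho$ there. The integral of $\rho$ over the shell is comparable to $\mathsf r(t)$. Since $\delta=o(\mathsf r(t))$, the lower bound in (ii) follows. \qed

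\medskip
It remains to remove the assumption $h_0\in C_b^\infty$, in both regimes. We mollify $h_0$. All estimates depend only on $\|h_0\|_{W^{N,\infty}}$. By (i) and uniqueness, the solutions converge at each time, locally uniformly and in $L^1$. By the uniform rate in (ii), the scattering states converge in $L^1$. For $\gamma\le-2$, their Maxwellian parameters are bounded in $W^{1,\infty}_{\rm loc}$ by \eqref{mom}, so the limit is a local Maxwellian. The estimates in (i)--(iii) pass to the limit.

\section{Proof of Theorem \ref{thm2}}

The map \eqref{scaling} conjugates free transport to $U_\tau$. Hence $F^\sharp(t)=mG(\tau)\circ U_\tau\Xi_0$. Put $F_\infty=mG_\infty\circ U_{\tau_\infty}\Xi_0$. A direct computation gives
\[
U_{\tau_\infty}\Xi_0(x,v)=\lim_{t\to\infty}\Xi_t(x+tv,v)
=\Big(\frac{\mathsf Bv}{\sqrt{\mathsf c}},\ -\sqrt{\mathsf c}\,x+\frac{(\mathsf A-\mathsf b)v}{\sqrt{\mathsf c}}\Big).
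\]
So a local Maxwellian $G_\infty$ corresponds to a function $F_\infty$ that is an isotropic Gaussian in $x$ for each $v$. Part (i) now follows from Theorem \ref{thm1}.

Put $\hat h(v)=\int h_0\cM_0\,dx\big/\int\cM_0\,dx$. Theorem \ref{thm1}(iii) becomes
\[
\Big|\frac{\int(F_\infty-\cM_0)\,dx}{\int\cM_0\,dx}-\hat h(v)\Big|\le C_\sharp\eps\lr v^{-c}.
\]
Let $\mathcal U$ be the set of $h_0$ in the ball for which
\[
\sup_v\lr v^c|\hat h(v)|>C_\sharp\|h_0\|_{W^{N,\infty}}.
\]
This set is open, and $F_\infty\ne\cM_0$ on it. Thus for $h_0\in\mathcal U$, the continuous function $\|F(t)-\cM(t)\|_{L^1}$ has a positive limit. If it vanished at some time, uniqueness would give $F=\cM$ afterwards. So its infimum is positive.

To prove density, take $h_0$ in the ball, a small $\varsigma>0$, and a fixed bump function $\chi\ge0$ with $\chi(0)>0$. Add $\pm\varsigma\chi(x-x_0)\chi(v-v_0)$ to $h_0$, where $x_0$ is the center of the Gaussian $\cM_0(\cdot,v_0)$. For one choice of sign, the new function has $|\hat h(v_0)|\ge c'\varsigma$, with $c'$ independent of $v_0$. So it lies in $\mathcal U$ when $|v_0|$ is large.

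The change in the conserved quantities tends to zero as $|v_0|\to\infty$. It can be cancelled by a correspondingly small combination of finitely many fixed test functions supported in the unit ball. This does not affect $\hat h(v_0)$. Starting from $h_0=0$ gives the examples in $C_c^\infty$. \qed

\section{Appendix: estimates for the collision operator}

\subsection{Pointwise estimates}
Put $u=v'_*$, $w=u-v$ and $\xi=v'-v$. Then $\xi\perp w$ and $v_*=u+\xi$. Carleman's representation (see \cite{Si}) states that
\begin{equation}\label{carl}
B\,d\sigma dv_*=\mathsf K(w,\xi)\,d\xi\,du,\qquad
\mathsf K=\frac{4B}{|w||v-v_*|}\sim\frac{|w|^\nu}{|\xi|^{2+2s}}\mathbf 1_{|\xi|\le|w|}.
\end{equation}
Here $d\xi$ is Lebesgue measure on the plane $w^\perp$, and $\mathsf K$ depends only on $|w|$ and $|\xi|$.

For $B^\iota$ we keep the upper bound on $\mathsf K$. Moreover $\theta\sim|\xi|/|w|$, and $\theta\min\{b,\iota/\theta\}$ is comparable to a decreasing function of $\theta$. Hence, uniformly in $\iota$,
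\begin{equation}\label{Kscale}
\mathsf K(w,\xi/\varsigma)\ls\varsigma\,\mathsf K(w,\xi)\qquad(0<\varsigma\le1).
\end{equation}
Integrating first in $\sigma$ or in $\xi$, and using $\nu>-3$, we get for each $\varkappa>0$
\begin{equation}\label{basic}
\int B\min\{1,|\xi|^2\}\big(\mu(v_*)^\varkappa+\mu(u)^\varkappa\big)\ls_\varkappa\lr v^\nu .
\end{equation}
The cancellation lemma \cite{ADVW} states that $\int B(f'_*-f_*)=S_B*f$, where
\[
S_B(w)=2\pi\int_0^{\pi/2}\sin\theta\Big[\frac{B(|w|/\cos\frac\theta2,\cos\theta)}{\cos^3\frac\theta2}-B(|w|,\cos\theta)\Big]d\theta .
\]
Thus $|S_B(w)|\ls|w|^\gamma$, for $B$ and uniformly for $B^\iota$.

\begin{lemma}\label{point}
Let $|\nabla^jV|\le\varrho\,\mu^{1/3}$ for $j\le2$. Then, for $B$ and uniformly for $B^\iota$,
\[
|\cS^Vk|\ls\varrho\lr v^\nu\|k\|_\infty,\qquad|\cJ^V_k\ell|\ls\varrho\lr v^\nu\|k\|_\infty\|\ell\|_{C^2}.
\]
\end{lemma}

\begin{proof}
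By \eqref{carl} and the cancellation lemma,
\begin{align*}
\cS^Vk&=\iint\mathsf K\,k(u)\big(V(u+\xi)-V(u)\big)\,d\xi du+S_B*(Vk),\\
\cJ^V_k\ell&=\iint\mathsf K\,k(u)V(u+\xi)\big(\ell(v+\xi)-\ell(v)\big)\,d\xi du .
\end{align*}
On $|\xi|\le1$, symmetrize in $\xi\to-\xi$. The two integrands are then bounded by $C\mathsf K\varrho\|k\|_\infty|\xi|^2\mu(u)^{1/4}$, multiplied in the second case by $\|\ell\|_{C^2(B(v,1))}$. On $|\xi|>1$, take absolute values. Now use \eqref{basic} and $\gamma<\nu$.
\end{proof}

\begin{lemma}\label{neg}
For $\kappa$ in a compact subset of $(0,1)$ and large $|v|$, $\cS^{\mu^{1-\kappa}}\mu^\kappa\le-c\lr v^\nu$.
\end{lemma}

\begin{proof}
The integrand is $B$ times
\[
\kappa(\mu'_*-\mu_*)-\big[(1-\kappa)\mu_*+\kappa\mu'_*-\mu_*^{1-\kappa}(\mu'_*)^\kappa\big].
\]
The first term contributes $O(\lr v^\gamma)$, by the cancellation lemma. The bracket is nonnegative. It is bounded below on $\{|v_*|\le1,\ 3\le|\xi|\le4\}$. By (A1), this set has $B\,d\sigma dv_*$-measure comparable to $\lr v^\nu$ for large $|v|$.
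\end{proof}

\subsection{Estimates in $L^2$}\label{apx2}
Here $\gamma\le-2$. Define
\begin{gather*}
\tn f^2=\int\lr v^\nu f^2dv+\int B\mu_*(f'-f)^2\,dv,\\
\|f\|_\beta=\tn{\mu^{-\beta/2}f},\qquad
[f]_\beta=\sum_{j\le2}\sup_v\lr v^8\,|\nabla^j(\mu^{-\beta/2}f)| .
\end{gather*}
The norm $\tn\cdot$ is equivalent to the non-isotropic norm of Alexandre, Morimoto, Ukai, Xu and Yang. We quote the following facts from \cite[Section 2]{AMUXY}; see also \cite{GS}. They hold for all $\gamma>-3$ and $0<s<1$, and they are unchanged if $b$ is replaced by a comparable function.

\begin{lemma}[\cite{AMUXY}]\label{amuxy}
{\rm(a)} $\|\lr v^{\gamma/2}f\|_{H^s}\ls\tn f\ls\|\lr v^{\nu/2}f\|_{H^s}$. In particular, multiplication by a Schwartz function is bounded for $\tn\cdot$.

{\rm(b)} Replacing $\mu_*$ by a positive power of $\mu_*$ gives an equivalent norm.

{\rm(c)} If $\int f\,(1,v,|v|^2)\,dv=0$, then $\lr{\cL_\mu f,f/\mu}\le-c\|f\|_1^2$.
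\end{lemma}

\begin{lemma}\label{tri}
Uniformly in $\beta\in[0.9,1]$,
\begin{equation}\label{trieq}
|\lr{\cL_fg,\phi}|\ls[f]_\beta\,\|g\|_\beta\,\|\mu^\beta\phi\|_\beta .
\end{equation}
There is $c_0>0$ such that $[f-\mu^\beta]_\beta\le c_0$ implies
\begin{equation}\label{coer}
\lr{\cL_f(\mu^\beta\phi),\phi}\le-c\|\mu^\beta\phi\|_\beta^2+C\int\mu^{3/2}\phi^2dv .
\end{equation}
\end{lemma}

\begin{proof}
Put $V=\mu^{\beta/2}$, $k=f/V$, $\ell=g/V$ and $\varphi=V\phi$. Normalize $[f]_\beta=1$.

\underline{\it Estimate of $\Q(f,g)$.} We have $\lr{\Q(f,g),\phi}=\lr{\cJ^V_k\ell+\ell\,\cS^Vk,\varphi}$. Lemma \ref{point} handles the term with $\cS^V$. The part $|\xi|>1$ of the other term is at most
\[
C\Big(\int BV_*(\ell'-\ell)^2dv\Big)^{1/2}\Big(\int BV_*\mathbf 1_{|\xi|>1}\varphi^2dv\Big)^{1/2}\ls\tn\ell\,\tn\varphi,
\]
by Lemma \ref{amuxy}(b) and \eqref{basic}. Exchanging pre- and post-collisional velocities, the part $|\xi|\le1$ equals
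\[
\frac12\int B\mathbf 1_{|\xi|\le1}(\ell'-\ell)\big(V_*k'_*\varphi-V'_*k_*\varphi'\big)\,dv .
\]
The last factor is $O\big(\mu_*^{1/3}(|\varphi'-\varphi|+|\xi||\varphi|)\big)$. The Cauchy--Schwarz inequality gives the same bound.

\underline{\it Estimate of $\Q(g,f)$.} With $\Phi(\xi)=V(u+\xi)k(v+\xi)$,
\[
V^{-1}\Q(g,f)=\iint\mathsf K\,\ell(u)\big(\Phi(\xi)-\Phi(0)\big)\,d\xi du+k\,\big(S_B*(V\ell)\big).
\]
For $|\xi|\le|w|$ we have $|u|+|v|\le3(|u+\xi|+|v+\xi|)$. Hence $|\nabla^2\Phi|\ls(\lr u+\lr v)^{-8}$. Symmetrize in $\xi$ and use $\int\mathsf K|\xi|^2d\xi\ls|w|^{\gamma+2}$. This gives
\[
|V^{-1}\Q(g,f)|\ls\int|u-v|^\gamma(\lr u+\lr v)^{-6}|\ell(u)|\,du .
\]
Since $-3<\gamma<\nu<0$, Schur's test bounds the pairing with $\varphi$ by $C\|\lr v^{\nu/2}\ell\|_{L^2}\|\lr v^{\nu/2}\varphi\|_{L^2}$. This proves \eqref{trieq}.

\underline{\it Coercivity.} By Lemma \ref{amuxy}(b), dilation by $\sqrt\beta$ changes $\tn\cdot$ by a bounded factor. So Lemma \ref{amuxy}(c) holds uniformly with $\mu^\beta$ in place of $\mu$. Dropping the orthogonality condition costs
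\[
C\Big|\int\mu^\beta\phi\,(1,v,|v|^2)\,dv\Big|^2\le C\int\mu^{3/2}\phi^2dv .
\]
This proves \eqref{coer} for $f=\mu^\beta$. The general case follows from \eqref{trieq}.
\end{proof}

\end{document}
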